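\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\er}{\mathsf{e}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\rr}{\mathtt{r}}
\newcommand{\ta}{\mathtt{a}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Wr}{Wr}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defin}{Definition}[section]
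\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\title{Almost-periodic vortex patches\\ for Euler equations in the unit disc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct vortex patches in the unit disc whose boundary is analytic and oscillates with infinitely many rationally independent frequencies. They fill embedded infinite-dimensional invariant tori, which exist arbitrarily close to the Rankine vortex of \emph{every} radius $b\in(0,1)$. If the radius is taken in a set of almost full measure, one can also prescribe any finite family of leading modes and their small amplitudes. This extends the quasi-periodic result of Hassainia and Roulley. The proof is carried out in Lagrangian variables. It rests on an exponentially accurate formula for the effect of the wall on the high Floquet frequencies of a quasi-periodic patch.
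\end{abstract}

\tableofcontents

\section{Introduction}

An ideal incompressible fluid in the unit disc $\mathbb{D}\subset\mathbb{C}$ is governed by
\begin{equation}\label{euler}
\partial_t\boldsymbol{\omega}+\nabla^\perp\boldsymbol{\Psi}\cdot\nabla\boldsymbol{\omega}=0,\qquad
\boldsymbol{\Psi}(t,z)=\frac1{2\pi}\int_{\mathbb{D}}\log\Big|\frac{z-\zeta}{1-z\bar\zeta}\Big|\,\boldsymbol{\omega}(t,\zeta)\,dA(\zeta).
\end{equation}
By Yudovich's theorem \cite{Y63}, each bounded initial vorticity generates a unique global bounded weak solution. Characteristic functions of domains remain of that form and are called vortex patches. The Rankine vortex $\mathbf{1}_{b\mathbb{D}}$, $0<b<1$, is stationary. A nearby patch of the same area is bounded by a curve $\theta\mapsto\sqrt{b^2+2r(t,\theta)}\,e^{\ii\theta}$, where $r$ has zero mean, and \eqref{euler} becomes the quasi-linear equation
\begin{equation}\label{contour}
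\partial_tr+\partial_\theta\Big[\boldsymbol{\Psi}\big(t,\sqrt{b^2+2r}\,e^{\ii\theta}\big)\Big]=0.
\end{equation}
Its linearization at $r=0$ is solved by the sums
\begin{equation}\label{linsol}
\sum_{j\geqslant1}\ta_j\cos\big(j\theta-\Omega_j(b)t\big),\qquad \Omega_j(b)=\tfrac12\big(j-1+b^{2j}\big).
\end{equation}

A single term of \eqref{linsol} continues into a branch of rigidly rotating patches. This was shown in \cite{HHHM}, after the work of Burbea \cite{B82} in the plane. Finite sums were treated by Hassainia and Roulley \cite[Thm.~1.1]{HR}. Given a finite set of modes and small amplitudes, they obtained a quasi-periodic solution of \eqref{contour} of Sobolev regularity, for $b$ in a Cantor-like set which depends on the amplitudes and has asymptotically full measure. Quasi-periodic patches have also been found near Kirchhoff ellipses \cite{BHM}, near annuli \cite{HHR1} and for other active scalar equations \cite{GIP,HHM,HmR}. Non-rigid periodic patches in bounded domains are constructed in \cite{HHR2}. All these solutions have finitely many frequencies.

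Our purpose is to go beyond \cite{HR} in two respects: we excite infinitely many modes, and we reach every radius. For $\sigma>0$, let $\cH_\sigma$ be the space of bounded holomorphic $2\pi$-periodic functions on $\{|\im\theta|<\sigma\}$. For a finite or infinite set $\bS\subset\N^*$, we give $\T^\bS$ the product topology and put $\jmath=(j)_{j\in\bS}$. We denote by $\Z^\bS$ the group of \emph{finitely supported} integer vectors.

\begin{defin}\label{deftorus}
An invariant torus with sites $\bS$ and frequency vector $\omega\in\R^\bS$ is a continuous injective map $\rr:\T^\bS\to\cH_\sigma$, whose values are real on $\T$ and have zero mean, such that
\begin{enumerate}[label=(\roman*)]
\item $r(t,\theta)=\rr(\varphi+\omega t,\theta)$ solves \eqref{contour} for every $\varphi\in\T^\bS$;
\item $\omega\cdot l\neq0$ for every $l\in\Z^\bS\setminus\{0\}$;
\item $\rr(\varphi,\theta)=\rr(\varphi+\jmath\theta,0)=\rr(-\varphi,-\theta)$.
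\end{enumerate}
\end{defin}

Every solution on such a torus is dense in it and is almost-periodic in $\cH_\sigma$ in the sense of Bohr. Our first result is set in the framework of \cite{HR}.

\begin{theo}\label{thm1}
Let $0<b_0<b_1<1$, let $\bS\subset\N^*$ have $d\geqslant1$ elements and let $\kappa>0$. There exist $\sigma,\varepsilon_0,C>0$ with the following property. For every $\ta\in(0,\varepsilon_0]^\bS$ there are an infinite set $\bS_\infty\supset\bS$ and a compact set $\cC_\infty\subset[b_0,b_1]$, with
$$|\cC_\infty|\geqslant b_1-b_0-\kappa,$$
such that, for each $b\in\cC_\infty$, equation \eqref{contour} has an invariant torus with sites $\bS_\infty$ satisfying
$$\sup_{\varphi}\Big\|\rr(\varphi,\theta)-\sum_{j\in\bS}\ta_j\cos(\varphi_j+j\theta)\Big\|_{\cH_\sigma}\leqslant C|\ta|^2,\qquad|\omega_j+\Omega_j(b)|\leqslant Cj|\ta|\quad(j\in\bS_\infty).$$
The solutions on this torus are not quasi-periodic. The torus is a uniform limit of invariant tori of dimensions $d,d+1,d+2,\dots$ obeying the same estimates, the first of which has sites $\bS$.
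\end{theo}

The first torus of this sequence carries solutions of the kind found in \cite{HR}, now with analytic boundary. In our second result no radius is excluded.

\begin{theo}\label{thm2}
Let $b\in(0,1)$ be arbitrary. There exists $\sigma>0$ such that, for every $\varepsilon>0$, the ball of radius $\varepsilon$ in $\cH_\sigma$ contains a continuum of pairwise disjoint invariant tori of \eqref{contour} with infinitely many sites. The solutions on these tori are almost-periodic and not quasi-periodic. The same ball contains a continuum of pairwise disjoint invariant tori of each finite dimension $d\geqslant1$.
\end{theo}

The sites in $\bS_\infty\setminus\bS$, and those of Theorem \ref{thm2}, are selected during the proof. Each must be large compared with the previous data, and the amplitudes decrease very fast. We make no claim about a prescribed infinite set of sites, such as $\N^*$.

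Let us place these results within infinite-dimensional KAM theory. The idea of reaching an infinite-dimensional torus through a sequence of finite-dimensional ones is taken from P\"oschel \cite{P02}, who had infinitely many external parameters at his disposal. Finitely many such steps without external parameters appear in \cite{BB11}. Bernier, Gr\'ebert and Robert \cite{BGR} completed the program for nonlinear Schr\"odinger equations without parameters, using sparse sites, and Bernier and Procesi \cite{BP} removed the sparsity. A perturbed modified KdV equation and generalized Benjamin--Ono equations were treated very recently by Wu and Yuan \cite{WY} and by Huang \cite{H26}. In these four works the dispersion has higher order than the nonlinearity, and each new amplitude serves as a new parameter through a twist condition. For a forced quasi-linear Airy equation, see \cite{CMP}. Franzoi and Montalto \cite{FM} built smooth almost-periodic Euler flows on tori by an explicit construction, without KAM methods. To our knowledge, vortex patches with infinitely many independent frequencies had not been constructed before.

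\medskip
We now describe the proof, which does not use the theorem of \cite{HR}. The boundary is parametrized by fluid particles. In these variables the linearized equation for the normal displacement has no transport term. Its generator is half the Hilbert transform plus an operator with analytic kernel. The Floquet frequencies $\lambda_j$ of a quasi-periodic patch therefore tend to $\frac12$ exponentially fast. For travelling waves this accumulation is harmless, because momentum conservation removes the divisors $\lambda_j-\lambda_k$. A Newton scheme then allows us to excite one more mode $J$ on a one-parameter family of reducible tori, under a transversality condition (Proposition \ref{add}).

The main difficulty is to verify that condition infinitely many times with a single parameter $s$. We prove in Proposition \ref{asym} that, on each of our tori,
$$\tfrac12-\lambda_j=\tfrac12\int e^{j\xi}g+O(\vartheta^j),\qquad g>0,\quad\vartheta<\min e^\xi,$$
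where $\xi$ describes the position of the wall in the complexified particle label. This formula has two consequences. The sequence $\frac12-\lambda_j$ is eventually strictly decreasing and strictly convex, which rules out the resonances that $s$ cannot remove. Moreover, its $m$-th derivative in $s$ has exact order $j^m(\frac12-\lambda_j)$, so a sufficiently high frequency is independent of all the previous ones. No twist condition is needed for the added modes. In Theorem \ref{thm1} the parameter is the radius. In Theorem \ref{thm2} it is the amplitude of a rotating patch.

Several tools are classical. Contour dynamics in particle labels is presented in \cite[Ch.~8]{MB}. Correcting a torus together with its normal form goes back to Moser \cite{M67} and Eliasson \cite{E88}. Transversality through higher derivatives is due to R\"ussmann \cite{R01}; it was brought to PDEs in \cite{BBM} and to the present problem in \cite{HR}. Momentum conservation is used as in \cite{BFM}. Normal frequencies with a finite limit also occur in \cite{Yu}.

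\paragraph{Notations.}
\begin{enumerate}[label=\textbullet]
\item Integrals over tori are normalized to have total mass one. For $l\in\Z^\bS$ we set $|l|=\sum_jj|l_j|$, so that $|\jmath\cdot l|\leqslant|l|$.
\item $(\be_j)_{j\in\bS}$ is the canonical basis of $\Z^\bS$. We put $\be_{-j}=-\be_j$, and $\be_j=0$ if $j\notin\pm\bS$.
\item For $f=\sum f_le^{\ii l\cdot\varphi}$ and $\eta\in\R^\bS$, the operator $D_\eta=-\ii\eta\cdot\partial_\varphi$ multiplies $f_l$ by $\eta\cdot l$. We write $D=D_\jmath$ and $D_k=D_{\be_k}$. The projector on the modes with $\jmath\cdot l=0$ is $\Pi_0f(\varphi)=\int_\T f(\varphi+\jmath\alpha)d\alpha$.
\item $\Wr(f_1,\dots,f_d)=\det(\partial_s^{m-1}f_k)_{1\leqslant m,k\leqslant d}$ is the Wronskian.
\item Up to Section \ref{seclimit} included, $b\in[b_0,b_1]$, where $0<b_0\leqslant b_1<1$ and $b_1^2<b_0$. We fix $0<\sigma_-<\sigma_+$ such that
\begin{equation}\label{widths}
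b_1e^{\sigma_+}<1<b_0e^{2\sigma_-}.
\end{equation}
All constants may depend on these four numbers. We put $\beta=b^2$.
\end{enumerate}

\section{Lagrangian reformulation}

In this section we write the equation for the particles on the boundary and relate it to \eqref{contour}. The set $\bS$ is finite unless otherwise stated.

\subsection{Equation satisfied by the particle trajectories}

Write the patch as $b\,\mathsf{D}$. In the rescaled variable the velocity is $u=2\ii\partial_{\bar z}\psi$, with
$$\psi(z)=\frac1{2\pi}\int_{\mathsf D}\log\frac{|z-\zeta|}{|1-\beta z\bar\zeta|}\,dA(\zeta).$$
Stokes' formula gives
\begin{equation}\label{vel}
u(z)=\frac1{4\pi}\oint_{\partial\mathsf D}\frac{\zeta-z}{\bar\zeta-\bar z}\,d\bar\zeta+\frac1{4\pi}\oint_{\partial\mathsf D}\frac{\beta|\zeta|^2}{1-\beta\bar z\zeta}\,d\zeta.
\end{equation}
A family of simple curves $z(t,\cdot)$ with $\partial_tz=u(z)$ defines a patch solution of \eqref{euler}. Given $Z:\T^\bS\to\mathbb C$, smooth and close to $1$, and given $\nu\in\R^\bS$ and $c\in\R$, we consider
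\begin{equation}\label{ansatz}
z_\varphi(\alpha)=e^{\ii\alpha}Z(\varphi+\jmath\alpha),\qquad z(t,\alpha)=e^{\ii ct}z_{\varphi+\nu t}(\alpha),\qquad Y=(1+D)Z.
\end{equation}
Inside kernels we write $w=e^{\ii\alpha}$ and $w'=e^{\ii\alpha'}$, while $f$ and $f'$ stand for $f(\varphi+\jmath\alpha)$ and $f(\varphi+\jmath\alpha')$. We set
$$Q=\frac{wZ-w'Z'}{w-w'}.$$

\begin{lem}
For \eqref{ansatz} one has $\partial_tz-u(z)=\ii e^{\ii(\alpha+ct)}\cF(\varphi+\jmath\alpha+\nu t)$, where
\begin{equation}\label{defF}
\cF=D_\nu Z+cZ-V,\qquad
V(\varphi+\jmath\alpha)=\frac12\int_\T\Big(\frac{Q}{\bar Q}\,\bar Y'+\frac{\beta\bar ww'|Z'|^2Y'}{1-\beta\bar ww'\bar ZZ'}\Big)d\alpha'.
\end{equation}
\end{lem}
\begin{proof}
Formula \eqref{vel} commutes with rotations. Insert in it $z=wZ$, $\zeta=w'Z'$, $d\zeta=\ii w'Y'd\alpha'$ and $(\zeta-z)/(\bar\zeta-\bar z)=-ww'Q/\bar Q$. This gives $u=\ii wV$.
\end{proof}

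We look for reversible solutions, that is, for $Z$ with real Fourier coefficients. Then $\cF$ also has real coefficients. A function with real coefficients is real-valued if and only if it is even, and purely imaginary if and only if it is odd.

\subsection{Area and radial deformation}

The curve $z_\varphi$ encloses the area $\pi\Pi_0(\bar ZY)(\varphi)$. We impose
\begin{equation}\label{area}
\Pi_0(\bar ZY)=1.
\end{equation}
The \emph{normal component} of a variation $h$ of $Z$ is $\rho=\re(\bar hY)$. If $Z$ satisfies \eqref{area} and $\Pi_0\rho=0$, then \eqref{area} also holds for
\begin{equation}\label{normalize}
\mathcal N(Z,h)=(Z+h)\big(1+\Pi_0(\bar h(1+D)h)\big)^{-1/2},
\end{equation}
which differs from $Z+h$ by a term quadratic in $h$.

Let $\rr(\varphi,\cdot)$ be the radial deformation of the curve $bz_\varphi$. Explicitly,
\begin{equation}\label{polar}
\rr\big(\varphi,\theta_\varphi(\alpha)\big)=\tfrac{\beta}2(Z\bar Z-1)(\varphi+\jmath\alpha),\qquad\theta_\varphi(\alpha)=\alpha+\tfrac1{2\ii}\log(Z/\bar Z)(\varphi+\jmath\alpha).
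\end{equation}
Differentiating with respect to $Z$, we find
\begin{equation}\label{dr}
d\rr[h]\big(\varphi,\theta_\varphi(\alpha)\big)\,\partial_\alpha\theta_\varphi(\alpha)=\beta\rho(\varphi+\jmath\alpha).
\end{equation}
By \eqref{area}, $\rr$ has zero mean. The identities $e^{\ii a}z_\varphi(\alpha)=z_{\varphi-\jmath a}(\alpha+a)$ and $z_{-\varphi}(-\alpha)=\overline{z_\varphi(\alpha)}$ give property (iii) of Definition \ref{deftorus}. If $\cF=0$, the first of them also gives property (i), with
\begin{equation}\label{omega}
\omega=\nu-c\jmath.
\end{equation}

\section{Linearization and equilibrium frequencies}

We show here that the linearized equation is triangular in the normal and tangential components, up to terms that vanish on exact solutions. We then examine the small divisors at the Rankine vortex.

\subsection{Linearized operator}

Consider the smooth kernel
\begin{equation}\label{defK}
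K=\log|Q|-\log|1-\beta w\bar w'Z\bar Z'|=\sum_{j-k=\jmath\cdot l}K_{jk}(l)\,e^{\ii(l\cdot\varphi+j\alpha-k\alpha')}.
\end{equation}
By an \emph{operator} we mean a matrix $A_{jk}(\varphi)=\sum_lA_{jk}(l)e^{\ii l\cdot\varphi}$, $j,k\in\Z\setminus\{0\}$, whose entries satisfy the momentum condition $j-k=\jmath\cdot l$. It acts on functions with $\Pi_0f=0$ by
$$(Af)_l=\sum_{l'}A_{\jmath\cdot l,\,\jmath\cdot l'}(l-l')f_{l'}.$$
We denote by $(D_\nu A)$ the operator with entries $(\nu\cdot l)A_{jk}(l)$, and by $\sgn$ the diagonal operator with entries $\sgn(j)$. Define
\begin{equation}\label{defL}
R_{jk}(l)=jK_{jk}(l),\qquad M=\tfrac12\sgn-R,\qquad\cL=D_\nu-M,\qquad p_k=\ii\im(\bar YD_kZ)\quad(k\in\bS).
\end{equation}
Below, $d\cF$ is the differential with respect to $Z$.

\begin{lem}\label{lin}
Assume \eqref{area}. Then $\Pi_0\im(\bar Y\cF)=0$ and $\Pi_0p_k=0$. If $h$ has normal component $\rho$ with $\Pi_0\rho=0$, and if $\chi$ is purely imaginary, then
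\begin{align}
\ii\im\big(\bar Yd\cF[h]\big)&=\cL\rho-\ii\im\big(\bar h(1+D)\cF\big),\label{normal}\\
d\cF[\chi Y]&=YD_\nu\chi+\chi(1+D)\cF,\label{tangent}\\
\cL p_k&=\im\big(\bar Y\partial_{\varphi_k}\cF+(\partial_{\varphi_k}\bar Z)(1+D)\cF\big).\label{kernel}
\end{align}
\end{lem}
\begin{proof}
Put $x\wedge y=\im(\bar xy)$ and $E=z_t-u(z)$. Since $\nabla\psi\cdot y=y\wedge u$, we have
\begin{equation}\label{wedge}
E\wedge z_\alpha=z_t\wedge z_\alpha+\partial_\alpha[\psi(z)].
\end{equation}
The integral of the right-hand side in $\alpha$ is proportional to the time derivative of the area. Hence $\Pi_0\im(\bar Y\cF)=0$. Similarly, $\ii p_k$ is the normal component of $\partial_{\varphi_k}Z$, and the area does not depend on $\varphi$. Hence $\Pi_0p_k=0$.

Let $\dot z$ be the variation of $z$ induced by $h$, so that $\rho=\dot z\wedge z_\alpha$. The variation of $\psi(z)$ is $\dot z\wedge u+\mathcal G\rho$, where
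$$\mathcal G\rho=\int_\T\big(\log|w-w'|+K\big)\rho'\,d\alpha'$$
accounts for the motion of the domain. Moreover,
$$\dot z_t\wedge z_\alpha+z_t\wedge\dot z_\alpha=\partial_t\rho-\partial_\alpha(\dot z\wedge z_t).$$
Varying \eqref{wedge} therefore gives
$$\dot E\wedge z_\alpha=\partial_t\rho+\partial_\alpha\mathcal G\rho-\dot z\wedge E_\alpha.$$
Convolution with $\log|w-w'|$ has symbol $-1/(2|j|)$, so $\partial_t+\partial_\alpha\mathcal G=\ii\cL$. Substituting $z_\alpha=\ii e^{\ii(\alpha+ct)}Y$ and $E_\alpha=-e^{\ii(\alpha+ct)}(1+D)\cF$, we obtain \eqref{normal}.

A variation $\dot z=\tau z_\alpha$ with $\tau$ real is a change of labels, so that $\dot E=\tau_tz_\alpha+\tau E_\alpha$. With $\tau=-\ii\chi$, this is \eqref{tangent}. Finally, translation invariance gives $d\cF[\partial_{\varphi_k}Z]=\partial_{\varphi_k}\cF$, and \eqref{kernel} follows from \eqref{normal}.
\end{proof}

\subsection{Small divisors at the equilibrium}

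For $Z=1$ and $c=\frac12$ we have $\cF=0$, and $M$ is diagonal with entries
$$\lambda_j^0=\tfrac12\sgn(j)\big(1-\beta^{|j|}\big).$$
Note that $\lambda_j^0-\frac j2=-\Omega_j(b)$ for $j\geqslant1$, in agreement with \eqref{omega}.

Let $(\lambda_j)_{j\in\Z}$ be an odd sequence that tends to $\frac12$ as $j\to+\infty$, and let $\nu=(\lambda_j)_{j\in\bS}$. The \emph{divisors} associated with $\bS$ are
\begin{equation}\label{divisors}
\Delta_{\ell,j,k}=\nu\cdot\ell-\lambda_j+\lambda_k,\qquad\ell\in\Z^\bS\setminus\{0\},\quad j,k\in\Z\setminus(\pm\bS),\quad j-k=\jmath\cdot\ell.
\end{equation}
The indices $j=0$ and $k=0$ are allowed. For fixed $\ell$, the divisors tend to $\nu\cdot\ell$ as $|k|\to\infty$. We shall use the symmetries
\begin{equation}\label{symdiv}
\Delta_{\ell,j,k}=\Delta_{\ell,-k,-j}=-\Delta_{-\ell,k,j}.
\end{equation}
The first part of the next lemma is a variant of the transversality lemma of \cite{HR}.

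\begin{lem}\label{eqtrans}
Take $\lambda=\lambda^0$.
\begin{enumerate}[label=(\roman*)]
\item If $\bS$ has at most $d$ elements, there is $\rho_0>0$ such that all the divisors satisfy
$$\max_{0\leqslant m\leqslant d+2}|\partial_b^m\Delta_{\ell,j,k}|\geqslant\rho_0|\ell|\quad\text{on }[b_0,b_1].$$
\item If $\bS=\{J\}$ and $b$ is fixed, there is $\rho_0>0$ such that all the divisors satisfy $|\Delta_{\ell,j,k}|\geqslant\rho_0|\ell|$.
\end{enumerate}
\end{lem}
\begin{proof}
\textbf{(i)} Otherwise there is a sequence $(b,\ell,j,k)$ along which the maximum is $o(|\ell|)$. After extraction, $b$, $\ell/|\ell|$ and $1/|\ell|$ converge, and each of $j,k$ is constant or tends to $\pm\infty$. Then $\Delta/|\ell|$ converges in $C^{d+2}$ to a polynomial with at most $d+3$ monomials. This polynomial is not zero, because $j,k\notin\pm\bS$. It has a positive root of multiplicity at least $d+3$, which contradicts Descartes' rule of signs.

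\textbf{(ii)} By \eqref{symdiv}, we may assume $\ell=n\be_J$ with $n\geqslant1$, and $j\geqslant|k|$. We have $\Delta\geqslant n\lambda_J-1$, and $\Delta\to n\lambda_J$ as $k\to\infty$. So it suffices to show that no divisor vanishes. The function $x\mapsto\lambda_x=\frac12(1-\beta^x)$ is strictly concave on $\R_+$ and vanishes at $0$.

If $k\geqslant0$, then $\lambda_j-\lambda_k\leqslant\lambda_{nJ}\leqslant n\lambda_J$. Equality throughout forces $k=0$ and $n=1$, hence $j=J$, which is excluded. If $k<0$ and $n=1$, then $\lambda_j+\lambda_{|k|}>\lambda_J$. If $k<0$ and $n\geqslant2$, then $\lambda_j+\lambda_{|k|}\leqslant2\lambda_{nJ/2}\leqslant n\lambda_J$, and equality throughout again forces $j=J$.
\end{proof}

\section{Functional framework}

This section introduces the norms, the class of parameter-dependent objects and the normal form used in the iteration.

\subsection{Functions and kernels}

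For $\sigma\in[\sigma_-,\sigma_+]$, define the spaces of functions $\cA_\sigma$, $\cA_\sigma^1$ and the space of kernels $\cB_\sigma$ by the norms
\begin{gather*}
\|f\|_{\cA_\sigma}=\sum_le^{\sigma(|l|+|\jmath\cdot l|)}|f_l|,\qquad\|f\|_{\cA^1_\sigma}=\sum_l(1+|l|)e^{\sigma(|l|+|\jmath\cdot l|)}|f_l|,\\
\|A\|_{\cB_\sigma}=\sum_{j-k=\jmath\cdot l}e^{\sigma(|l|+|j|+|k|)}|A_{jk}(l)|.
\end{gather*}
All three are Banach algebras for the pointwise product, and complex conjugation is an isometry. Operators are measured in $\cB_\sigma$ as well. For the matrix product and the action on functions, the triangle inequality gives
$$\|A_1A_2\|_{\cB_\sigma}\leqslant\|A_1\|_{\cB_\sigma}\|A_2\|_{\cB_\sigma},\qquad\|Af\|_{\cA_\sigma}\leqslant\|A\|_{\cB_\sigma}\|f\|_{\cA_\sigma}.$$
Multiplying the coefficients by a polynomial of degree $m$ in the indices costs a factor $C\delta^{-m}$ if the width $\sigma$ is decreased by $\delta$. None of the norms changes when $\bS$ is enlarged.

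\begin{lem}\label{analytic}
There is $\delta_*>0$, independent of $\bS$ (finite or not) and of $\sigma$, such that the maps
$$(b,Z)\longmapsto Y^{\pm1},V\in\cA_\sigma,\qquad K\in\cB_\sigma,\qquad\rr\in C(\T^\bS,\cH_{\sigma_-})$$
are smooth, with uniformly bounded derivatives of each order, for $b$ near $[b_0,b_1]$ and $\|Z-1\|_{\cA_\sigma^1}<4\delta_*$. For such $Z$, the curves $bz_\varphi$ are simple and contained in $\mathbb D$.
\end{lem}
\begin{proof}
For $p\in\Z$, the quotient $(w^{p+1}-w'^{p+1})/(w-w')$ is, up to sign, a sum of $|p+1|$ monomials $w^mw'^n$ with $m+n=p$ and $|m|+|n|=|p|$. Taking $p=\jmath\cdot l$, we get $\|Q-1\|_{\cB_\sigma}\leqslant\|Z-1\|_{\cA_\sigma^1}$. The same bound holds for $\|Y-1\|_{\cA_\sigma}$. By \eqref{widths}, $\|\beta w\bar w'\|_{\cB_\sigma}=\beta e^{2\sigma}<1$. So the quotients and logarithms in \eqref{defF} and \eqref{defK} are convergent power series in a Banach algebra. Integration in $\alpha'$ maps $\cB_\sigma$ to $\cA_\sigma$.

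The map $\theta_\varphi$ is holomorphic on $\{|\im\alpha|<2\sigma_-\}$, where it is $O(\delta_*)$-close to the identity together with its derivative. By the holomorphic implicit function theorem, its inverse is defined on $\{|\im\theta|\leqslant\sigma_-\}$ and is analytic in $(Z,\bar Z)$. The statements on $\rr$ and on the curves follow from \eqref{polar}.
\end{proof}

The number $\delta_*$ will be decreased once more at the beginning of Section \ref{sechigh}, again independently of $\bS$ and $\sigma$.

\subsection{Dependence on the parameter}

Let $\cC\subset\R$ be compact, $E$ a Banach space and $q\geqslant1$. For $f:\cC\to E$ we set
$$|f|_q=\inf\Big\{\sum_{m=0}^q\frac1{m!}\sup_\R\|\partial_s^mF\|_E\ :\ F\in C^q(\R,E),\ F|_\cC=f\Big\}.$$
We call $f$ \emph{smooth} if $|f|_q<\infty$ for all $q$. When $E$ is one of the spaces of width $\sigma$ above, we speak of the norm of \emph{order} $(q,\sigma)$. These quotient norms are complete, and by the Leibniz rule bilinear estimates carry over to them.

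\begin{lem}\label{whitney}
Let $|f|_q\leqslant\sM$.
\begin{enumerate}[label=(\roman*)]
\item If $G$ has bounded derivatives of orders $0,\dots,q$ on the $\delta$-neighbourhood of $f(\cC)$, then $|G\circ f|_q\leqslant C(G,q,\delta,\sM)$. The constant does not depend on $\cC$.
\item At a non-isolated point of $\cC$, the derivatives $\partial_s^mF$, $m\leqslant q$, do not depend on the extension $F$.
\item As $t\to0^+$, the norm $|f(t\,\cdot)|_q$ on $t^{-1}\cC$ tends to $\sup_\cC\|f\|_E$.
\end{enumerate}
\end{lem}
\begin{proof}
Take an extension $F$ of norm at most $2\sM$. For $\eta>0$, mollifying an indicator function gives a cut-off $0\leqslant\chi_\eta\leqslant1$, equal to $1$ on $\cC$ and supported in the $\eta$-neighbourhood of $\cC$, with $|\partial_s^m\chi_\eta|\leqslant C_m\eta^{-m}$. For (i), use the extension $\chi_\eta G(F)$ with $\eta=\delta/(1+2\sM)$. For (iii), use $(\chi_\eta F)(t\,\cdot)$, let $t\to0$ and then let $\eta\to0$. For (ii), apply Rolle's theorem repeatedly to a linear functional of the difference of two extensions.
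\end{proof}

By (i) and Taylor's formula with integral remainder, the maps of Lemma \ref{analytic} satisfy Lipschitz and quadratic remainder estimates in these norms. A \emph{parameter set} is a compact subset of $[0,2]$ without isolated points. On such a set, derivatives are well defined and continuous by (ii). Any compact subset of $[0,2]$ becomes a parameter set after the removal of countably many points.

\subsection{Resonant operators and normal form}

From now on, functions and operators have real coefficients. An operator is \emph{even} if $A_{-j,-k}(-l)=A_{jk}(l)$, and \emph{odd} if $A_{-j,-k}(-l)=-A_{jk}(l)$. Even operators preserve the parity of functions and odd ones reverse it. The operator $M$ is odd.

The \emph{reduced index} of the entry $(j,k,l)$ is $\ell=l-\be_j+\be_k$. Put $j^\perp=0$ if $j\in\pm\bS$, and $j^\perp=j$ otherwise. With $\lambda$ and $\nu$ as in \eqref{divisors},
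\begin{equation}\label{reduced}
j^\perp-k^\perp=\jmath\cdot\ell,\qquad\nu\cdot l-\lambda_j+\lambda_k=\nu\cdot\ell-\lambda_{j^\perp}+\lambda_{k^\perp}.
\end{equation}
The entry is \emph{resonant} if $\ell=0$. By \eqref{reduced}, this happens in two cases only: either $j=k\notin\pm\bS$ and $l=0$, or $j,k\in\pm\bS$ and $l=\be_j-\be_k$. An operator having only entries of the second kind is called a \emph{block}.

Let $\cK^+$ and $\cK^-$ be the real spans of the functions $\cos\varphi_k$ and $\ii\sin\varphi_k$, $k\in\bS$, respectively. Let $\Pi$ be the Fourier projector on $\cK=\cK^+\oplus\cK^-$. Blocks commute with $\Pi$, and restriction to $\cK$ identifies the algebra of blocks with $\mathrm{End}(\cK)$.

\begin{defin}
A state of width $\sigma$ is a quadruple $X=(Z,\nu,c,\Phi)$ with the following properties. The function $Z$ satisfies \eqref{area} and $\|Z-1\|_{\cA_\sigma^1}\leqslant2\delta_*$. The operator $\Phi$ is even and invertible, with $\Phi^{\pm1}-\Id\in\cB_\sigma$. Finally,
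$$M_\Phi:=\Phi^{-1}\big(M\Phi-(D_\nu\Phi)\big)\in\tfrac12\sgn+\cB_\sigma.$$
\end{defin}

For a state we have $\cL\Phi=\Phi(D_\nu-M_\Phi)$. We decompose $M_\Phi$ into odd operators,
\begin{equation}\label{decomp}
M_\Phi=\Lambda+N+B+P,
\end{equation}
as follows.
\begin{enumerate}[label=\textbullet]
\item $P$ is the non-resonant part of $M_\Phi$.
\item $\Lambda=\mathrm{diag}(\lambda_j)$, with $\lambda_{\pm j}=\pm\nu_j$ for $j\in\bS$ and $\lambda_j=(M_\Phi)_{jj}(0)$ for $j\notin\pm\bS$. Together with $\lambda_0=0$, this defines the divisors of the state.
\item What remains is an odd block, which exchanges $\cK^+$ and $\cK^-$. We split it into a block $N$ vanishing on $\cK^-$ and a block $B$ vanishing on $\cK^+$. In particular, $N^2=0$.
\end{enumerate}

\begin{lem}\label{homological}
Consider a family of states over $\cC$ for which $\nu$ and $M_\Phi-\frac12\sgn$ have norms at most $\sM$ at order $(q,\sigma)$. Assume that, for some $\gamma\in(0,1)$ and $\tau>0$, all the divisors satisfy
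\begin{equation}\label{dioph}
|\Delta_{\ell,j,k}|\geqslant\gamma|\ell|^{-\tau}\quad\text{on }\cC.
\end{equation}
Then the following maps have inverses, which reverse parity:
\begin{enumerate}[label=(\alph*)]
\item $D_\nu$, on functions with zero mean over $\T^\bS$;
\item $D_\nu-\Lambda-N$, on functions with $\Pi_0f=\Pi f=0$;
\item $S\mapsto(D_\nu S)-[\Lambda+N,S]$, on non-resonant operators.
\end{enumerate}
From order $(q,\sigma)$ to order $(q,\sigma-\delta)$, the inverses are bounded by $C(\gamma\delta)^{-C}$, where $C=C(\bS,q,\tau,\sM)$.
\end{lem}
\begin{proof}
By \eqref{reduced}, the map $\mathcal DS=(D_\nu S)-[\Lambda,S]$ multiplies each non-resonant entry by a divisor. Multiplication by a block, on either side, preserves $(\ell,j^\perp,k^\perp)$. Hence $\mathrm{ad}_N=[N,\cdot]$ commutes with $\mathcal D$. Since $N^2=0$, we have $\mathrm{ad}_N^3=0$, and the inverse in (c) is
$$\mathcal D^{-1}+\mathcal D^{-2}\mathrm{ad}_N+\mathcal D^{-3}\mathrm{ad}_N^2.$$
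In (b), the operator $D_\nu-\Lambda$ multiplies the mode $l$ by $\Delta_{l-\be_j,j^\perp,0}$, where $j=\jmath\cdot l$, and it commutes with $N$. The inverse is $(D_\nu-\Lambda)^{-1}+(D_\nu-\Lambda)^{-2}N$. For (a), letting $k\to\infty$ in \eqref{dioph} gives $|\nu\cdot\ell|\geqslant\gamma|\ell|^{-\tau}$.

To estimate the inverses, extend $\nu$ and $\Lambda$ to $\R$. Replace $1/\Delta$ by $\chi(\gamma^{-1}|\ell|^\tau\Delta)/\Delta$, where the smooth function $\chi$ vanishes near $0$ and equals $1$ outside $(-1,1)$. The $C^q$ norm of this multiplier is at most $C(|\ell|/\gamma)^C$, and $|\ell|\leqslant|l|+2\max\bS$. The loss of width absorbs the powers of $|l|$.
\end{proof}

\section{Excitation of a normal mode}

The aim of this section is to pass from a family of tori to a nearby family with one more site. The tori are thin in some directions, and we keep track of this by fixing \emph{scales} $a_k\in(0,1]$, $k\in\bS$. For a state, put
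$$v_k=a_k^{-1}\Phi^{-1}p_k.$$
These functions are odd. Let $T$ be the matrix whose columns are the coordinates of $\Pi v_k$ in the basis $(\ii\sin\varphi_j)_{j\in\bS}$ of $\cK^-$.

Consider a family of states over $\cC$, with radius $b=b(s)\in[b_0,b_1]$. Its \emph{size} at order $(q,\sigma)$ is the largest of the norms of
\begin{equation}\label{list}
b,\ \nu,\ c,\ T^{-1};\qquad Z\in\cA^1_\sigma;\qquad a_k^{-1}D_kZ\in\cA_\sigma;\qquad\Phi^{\pm1}-\Id,\ M_\Phi-\tfrac12\sgn\in\cB_\sigma.
\end{equation}
The family is smooth if its size is finite for every $q$.

\begin{defin}
A reducible family is a smooth family of states over a parameter set such that $\cF=0$, $P=B=0$, and \eqref{dioph} holds for some $\gamma$ and $\tau$.
\end{defin}

The Rankine vortices form a reducible family, with $\bS=\varnothing$, $Z=1$, $c=\frac12$ and $\Phi=\Id$.

\subsection{The Newton step}

Given $0<\epsilon\leqslant\min_ka_k$, we define the \emph{error} of a family by
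$$\er=\epsilon^{-1}|\cF|_q+|P|_q,$$
where $\cF$ is measured in $\cA_\sigma$ and $P$ in $\cB_\sigma$.

\begin{lem}\label{newton}
Let $X$ be a smooth family over a compact set $\cC$, with size at most $\sM$ and error $\er$ at order $(q,\sigma)$. Assume \eqref{dioph}, and let $0<\delta<\min(1,\sigma-\sigma_-)$. There is $C=C(\bS,q,\tau,\sM)$ such that the following holds with $\Gamma=C(\gamma\delta)^{-C}$. If
$$\sup_\cC\|Z-1\|_{\cA_\sigma^1}+\Gamma\er\leqslant2\delta_*,$$
there is a smooth family $X^+$ of width $\sigma-\delta$ for which, at order $(q,\sigma-\delta)$, the quantities \eqref{list} have changed by at most $\Gamma\er$ and the error is at most $\Gamma\er^2$. The state $X^+(s)$ depends only on $X(s)$ and $b(s)$.
\end{lem}
\begin{proof}
We write $O(x)$ for a quantity of norm at most $C(\gamma\delta)^{-C}x$. Each of the finitely many operations below may use up a fixed fraction of $\delta$. No constant depends on $\epsilon$, on the scales or on $\cC$.

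\smallskip\noindent$\blacktriangleright$ \emph{The block $B$ is small.} We have $v_k=O(1)$. By \eqref{kernel} and $a_k\geqslant\epsilon$,
$$(D_\nu-\Lambda-N-B-P)v_k=a_k^{-1}\Phi^{-1}\cL p_k=O(\er).$$
Apply $\Pi$. Since $D_\nu-\Lambda$ vanishes on $\cK$ and $N$ vanishes on $\cK^-$, we get $B\Pi v_k=O(\er)$. The bound on $T^{-1}$ then gives
\begin{equation}\label{Bsmall}
B=O(\er).
\end{equation}

\noindent$\blacktriangleright$ \emph{Normal correction.} The function $f=\ii\im(\bar Y\cF)$ is odd, with $\Pi_0f=0$ and $f=O(\epsilon\er)$. As $T$ is invertible, there is a unique $\eta\in\R^\bS$ such that
$$\tilde f=\Phi^{-1}\Big(f+\sum_k\eta_kp_k\Big)\quad\text{satisfies}\quad\Pi\tilde f=0.$$
Moreover $a_k\eta_k=O(\epsilon\er)$. Hence $\eta=O(\er)$, while $\tilde f$ and $D_\eta Z$ are $O(\epsilon\er)$. Using Lemma \ref{homological}, set
$$v=-(D_\nu-\Lambda-N)^{-1}\tilde f,\qquad\rho=\Phi v,\qquad h_0=\rho/\bar Y.$$
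These functions are $O(\epsilon\er)$. The function $\rho$ is even, satisfies $\Pi_0\rho=0$, and is the normal component of $h_0$. By \eqref{Bsmall},
$$\cL\rho+f+\sum_k\eta_kp_k=-\Phi(B+P)v=O(\epsilon\er^2).$$
Let $G=\cF+d\cF[h_0]+D_\eta Z$, which is $O(\epsilon\er)$. The last identity and \eqref{normal} give $\im(\bar YG)=O(\epsilon\er^2)$. Therefore
$$G=G_1Y+O(\epsilon\er^2),\qquad G_1=\re(G/Y).$$

\noindent$\blacktriangleright$ \emph{Tangential correction.} Put
$$\dot c=-\int_{\T^\bS}G_1,\qquad\chi=-D_\nu^{-1}(G_1+\dot c),\qquad h=h_0+\chi Y.$$
These are $O(\epsilon\er)$. The function $\chi$ is odd, so $h$ has normal component $\rho$. Define
$$Z^+=\mathcal N(Z,h),\qquad\nu^+=\nu+\eta+\dot c\,\jmath,\qquad c^+=c+\dot c.$$
By Taylor's formula and \eqref{tangent},
$$\cF^+=\cF+d\cF[h]+D_\eta Z+\dot c\,Y+O(\epsilon\er^2)=(G_1+D_\nu\chi+\dot c)Y+O(\epsilon\er^2)=O(\epsilon\er^2).$$
The remainder contains the term $D_\eta h$, which is indeed $O(\epsilon\er^2)$.

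\smallskip\noindent$\blacktriangleright$ \emph{Correction of $\Phi$.} Compute $M_\Phi$ with $(Z^+,\nu^+)$ and the old $\Phi$. By \eqref{Bsmall}, the result is $\Lambda+N+H$, where $H$ is odd and $H=O(\er)$. Let $H_{\rm res}$ be the resonant part of $H$, and let $S=O(\er)$ be the even solution of
$$(D_\nu S)-[\Lambda+N,S]=H-H_{\rm res}.$$
For $\Phi^+=\Phi(\Id+S)$, the new conjugated operator is
$$(\Id+S)^{-1}\big((\Lambda+N+H)(\Id+S)-(D_{\nu^+}S)\big)=\Lambda+N+H_{\rm res}+O(\er^2).$$
Hence $P^+=O(\er^2)$.

Finally, $Z^+-Z=O(\epsilon\er)$ and $\epsilon\leqslant a_k$. So $a_k^{-1}D_kZ$, $v_k$ and $T$ change by $O(\er)$, and so does $T^{-1}$, by a Neumann series. All the operations used preserve smoothness, by Lemmas \ref{whitney}(i) and \ref{homological}.
\end{proof}

\subsection{Iteration and measure estimates}

Let $X$ be a reducible family and let $J\in\N^*\setminus\bS$. We may regard $Z$ and $\Phi$ as defined on $\T^{\bS\cup\{J\}}$, and we extend $\nu$ by $\nu_J=\lambda_J$. We say that $X$ is \emph{$(q,\rho_0)$-transversal at $J$} if all the divisors associated with $\bS\cup\{J\}$ satisfy
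\begin{equation}\label{trans}
\max_{0\leqslant m\leqslant q}|\partial_s^m\Delta_{\ell,j,k}|\geqslant\rho_0|\ell|\quad\text{on }\cC.
\end{equation}

\begin{prop}\label{add}
Fix $\bS$, $J\notin\bS$, $q\geqslant1$, positive numbers $\rho_0,\sM,\kappa$, and $\sigma_-<\hat\sigma<\sigma\leqslant\sigma_+$. There are $\epsilon_0,C>0$, depending only on these data, with the following property.

Let $X$ be a reducible family over $\cC$ which has size at most $\sM$ at order $(q+1,\sigma)$, satisfies $\|Z-1\|_{\cA_\sigma^1}\leqslant\delta_*$, and is $(q,\rho_0)$-transversal at $J$. Let $\mathfrak a\geqslant1$ be a smooth function on $\cC$ with $|\mathfrak a|_{q+1}\leqslant\sM$. Let $0<\epsilon\leqslant\epsilon_0$ satisfy $\epsilon\leqslant a_k$ for all $k\in\bS$.

Then there is a reducible family $\hat X$ with sites $\bS\cup\{J\}$ and width $\hat\sigma$, over a parameter set $\hat\cC\subset\cC$ with $|\cC\setminus\hat\cC|\leqslant\kappa$. At order $(q+1,\hat\sigma)$, and with $a_J=\epsilon$, its size is at most $C$ and
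\begin{equation}\label{close}
\hat Z=Z+\epsilon\mathfrak ah_J+O(\epsilon^2),\qquad(\hat\nu,\hat c,\hat\Phi,\hat\Lambda)=(\nu,c,\Phi,\Lambda)+O(\epsilon).
\end{equation}
The implied constants are at most $C$. The function $h_J=O(1)$ contains only modes with $l_J=\pm1$, satisfies $d\cF[h_J]=0$, and has normal component $\Phi\cos\varphi_J$.
\end{prop}
\begin{proof}
Let $d$ be the cardinality of $\bS\cup\{J\}$ and set $\tau=2q(d+2)$.

\smallskip\noindent$\blacktriangleright$ \emph{Measure estimate.} Let $(\tilde\nu,\tilde\Lambda)$ be frequencies defined on a compact subset of $\cC$ and sufficiently close to $(\nu,\Lambda)$ at order $(q+1,\sigma_-)$. We claim that \eqref{dioph} fails for them on a set of measure at most $C\gamma^{1/(2q)}$. Neither $C$ nor the required closeness depends on $\gamma$.

Extend $(\nu,\Lambda)$ and the difference separately to $\R$. The resulting functions $\tilde\Delta/|\ell|$ are bounded in $C^{q+1}(\R)$, and \eqref{trans} holds on $\cC$ with $\rho_0/2$. The same is true for their limits $\tilde\nu\cdot\ell/|\ell|$. Cut $[0,2]$ into a bounded number of short intervals. On each interval that meets $\cC$, each of these functions has a derivative of order at most $q$ whose modulus stays above $\rho_0/4$. We use the classical sublevel estimate: if $m\geqslant1$ and $|f^{(m)}|\geqslant1$ on an interval, then $\{|f|\leqslant\eta\}$ has measure at most $C_m\eta^{1/m}$ in that interval. It follows that
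$$\big|\{s\in\cC:|\tilde\Delta|\leqslant\eta\}\big|+\big|\{s\in\cC:|\tilde\nu\cdot\ell|\leqslant2\eta\}\big|\leqslant C\eta^{1/q},\qquad0<\eta<1.$$
We also have $|\tilde\lambda_j-\frac12\sgn j|\leqslant Ce^{-2\sigma_-|j|}$. For fixed $\ell$, all but $C(|\ell|+\log(1/\eta))$ of the divisors are therefore within $\eta$ of $\tilde\nu\cdot\ell$. Thus the set where some divisor with index $\ell$ has modulus less than $\eta$ has measure at most $C|\ell|\eta^{1/(2q)}$. Take $\eta=\gamma|\ell|^{-\tau}$ and sum over $\ell$ to obtain the claim.

We shall impose \eqref{dioph} with constant $\gamma$ on the initial and the final frequencies, and with constant $2^{-n}\gamma$ on the $n$-th iterate. Fix $\gamma$, independent of $\epsilon$, so that the total measure removed is at most $\kappa$.

\smallskip\noindent$\blacktriangleright$ \emph{Initialization.} Restrict to the set where $(\nu,\Lambda)$ satisfies \eqref{dioph} for $\bS\cup\{J\}$. Let $\rho_J=\Phi\cos\varphi_J$. The columns $\pm J$ of $N$ vanish and $\nu_J=\lambda_J$, so $\cL\rho_J=0$. By \eqref{normal}, the function $G_J=Y^{-1}d\cF[\rho_J/\bar Y]$ is real-valued. It contains only modes with $l_J=\pm1$. By \eqref{tangent},
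$$h_J=\rho_J/\bar Y-YD_\nu^{-1}G_J$$
has the stated properties.

Let $X_0$ be obtained from $X$ by replacing $Z$ with $\mathcal N(Z,\epsilon\mathfrak ah_J)$. We work at width $(\sigma+\hat\sigma)/2$. For $X_0$ we have $\cF=O(\epsilon^2)$ and $P=O(\epsilon)$, so its error is $\er_0=O(\epsilon)$.

We next bound the size of $X_0$. For $k\in\bS$, the function $v_k$ changes by a term $O(\epsilon/a_k)$ containing only modes with $l_J=\pm1$, plus a term $O(\epsilon^2/a_k)$. For the new site,
$$v_J=\mathfrak a\Phi^{-1}D_J\rho_J+O(\epsilon)=\mathfrak a\,\ii\sin\varphi_J+O(\epsilon).$$
Hence the new matrix is
$$T_0=\begin{pmatrix}T&0\\O(1)&\mathfrak a\end{pmatrix}+O(\epsilon),$$
and its inverse is bounded. The other quantities in \eqref{list} are bounded because $Z$ has changed by $O(\epsilon)$. So the size of $X_0$ is at most some $\sM_0$ that depends only on the data.

\smallskip\noindent$\blacktriangleright$ \emph{Convergence.} Given $X_n$, remove the parameters where \eqref{dioph} fails with constant $2^{-n}\gamma$. Then apply Lemma \ref{newton} with $q+1$ derivatives, size $\sM_0+1$ and $\delta=2^{-n-2}\min(1,\sigma-\hat\sigma)$. The constants satisfy $\Gamma_n\leqslant A^{n+1}$ for some $A\geqslant2$. Thus $x_n=A^{n+2}\er_n$ satisfies $x_{n+1}\leqslant x_n^2$.

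For $\epsilon_0$ small, induction shows that the quantities \eqref{list} move in total by at most $\sum x_n=O(\epsilon)$. So the hypotheses of Lemma \ref{newton} and of the measure estimate hold at each step, and $\|Z_n-1\|\leqslant\frac32\delta_*$. On the intersection of the compact sets, $X_n$ converges to a family $\hat X$ with $\cF=0$ and $P=0$. By \eqref{Bsmall}, also $B=0$. The corrections of $Z$ are at most $\epsilon\Gamma_n\er_n$, and their sum is $O(\epsilon^2)$. This proves \eqref{close}. We define $\hat\cC$ by imposing \eqref{dioph} on $\hat X$ and removing a countable set.

\smallskip\noindent$\blacktriangleright$ \emph{Smoothness.} Let $q'>q+1$. Let $A'$ be the analogue of $A$ for $q'$ derivatives and size $\sM_0+3$. Since $\er_n$ decays doubly exponentially, there is $n$ with $A'^{\,n+2}\er_n\leqslant\delta_*/10$. The family $X_n$ is smooth. By Lemma \ref{whitney}(iii), after a dilation of the parameter, its size with $q'$ derivatives is at most $\sM_0+2$ and the corresponding error is at most $A'^{\,-n-2}\delta_*/5$.

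The constants of Lemma \ref{newton} do not depend on the compact set, and the step is defined pointwise in $s$. The preceding argument, restarted at step $n$, therefore shows that the same iterates converge with $q'$ derivatives. Hence $\hat X$ is smooth.
\end{proof}

\section{Boundary effects on the high frequencies}\label{sechigh}

We now show that the transversality required in Proposition \ref{add} can be recovered after each step, provided that the next site is large.

\subsection{Asymptotics of the normal frequencies}

By \eqref{widths}, we may fix $\varrho$ with $1/b_0<\varrho<e^{2\sigma_-}$. As a function of $w$, the curve $z_\varphi$ extends holomorphically to $e^{-2\sigma_-}<|w|<e^{2\sigma_-}$. In logarithmic coordinates this extension is $O(\delta_*)$-close to the identity on a strip, together with its derivative. It therefore has an inverse $W_\varphi$ on $\{1/\varrho\leqslant|z|\leqslant\varrho\}$, which is analytic in $Z$ and satisfies
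$$|\log(W_\varphi/z)|+|z\partial_zW_\varphi/W_\varphi-1|\leqslant C_0\delta_*,$$
with $C_0$ independent of $\bS$. After rescaling, the wall is the circle $z=e^{\ii\theta}/b$. On this circle we set
$$\xi(\varphi,\theta)=-2\log|W_\varphi(z)|,\qquad g(\varphi,\theta)=\re\frac{z\partial_zW_\varphi(z)}{W_\varphi(z)}.$$
We decrease $\delta_*$ so that, for some fixed $\vartheta$,
\begin{equation}\label{theta}
\varrho^{-2}e^{2C_0\delta_*}<\vartheta<b_0^2e^{-2C_0\delta_*}\leqslant e^\xi\leqslant b_1^2e^{2C_0\delta_*}<1,\qquad g\geqslant\tfrac12.
\end{equation}
For $Z=1$ we have $\xi=\log\beta$ and $g=1$.

\begin{prop}\label{asym}
Let $X$ be a reducible family and put $\mu_j=\frac12-\lambda_j$. For every $q$, as $j\to+\infty$,
\begin{equation}\label{formula}
\Big|\mu_j-\frac12\int_{\T^\bS\times\T}e^{j\xi}g\,d\varphi\,d\theta\Big|_q=O(\vartheta^j).
\end{equation}
\end{prop}
\begin{proof}
All the estimates are in the norm $|\cdot|_q$, with constants that depend on the family.

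\smallskip\noindent$\blacktriangleright$ \emph{Reduction to the average of the kernel.} Take $j>\max\bS$. The entry $(j,j,0)$ of the identity $\Phi(\Lambda+N)=M\Phi-(D_\nu\Phi)$ reads $\mu_j\Phi_{jj}(0)=(R\Phi)_{jj}(0)$. Equivalently,
$$\mu_j-R_{jj}(0)=\sum_{k,l}R_{jk}(l)(\Phi-\Id)_{kj}(-l)-\mu_j(\Phi-\Id)_{jj}(0).$$
Since $|l|\geqslant|j-k|$, every entry in row $j$ or in column $j$ has weight at least $e^{2\sigma_-j}$ in $\cB_{\sigma_-}$. Each term on the right is a product of two such entries. Hence
$$\mu_j=jK_{jj}(0)+O(e^{-4\sigma_-j}).$$
Note that $e^{-4\sigma_-}<\varrho^{-2}<\vartheta$.

\smallskip\noindent$\blacktriangleright$ \emph{Negligible parts of the kernel.} We have
$$2K=\log Q+\log\bar Q-\log(1-\beta\bar ww'\bar ZZ')-\log(1-\beta w\bar w'Z\bar Z').$$
Write $\bar w=1/w$ and $\bar w'=1/w'$. The first three terms extend as bounded holomorphic functions to $1\leqslant|w|\leqslant e^{2\sigma_-}$, $e^{-2\sigma_-}\leqslant|w'|\leqslant1$. For the first two, this follows from the expansion of $Q$ in the proof of Lemma \ref{analytic}. For the third, it follows from $|w'/w|\leqslant1$. By Cauchy's estimate, their coefficients of $w^jw'^{-j}$ are $O(e^{-4\sigma_-j})$. Expanding the last logarithm, we obtain
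\begin{equation}\label{series}
\mu_j=\int_{\T^\bS}\sum_{n\geqslant1}\frac{j\beta^n}{2n}|y_{n}|^2d\varphi+O(\vartheta^j),\qquad y_{n}=\frac1{2\pi\ii}\oint z_\varphi(w)^nw^{-j-1}dw.
\end{equation}

\noindent$\blacktriangleright$ \emph{Summation.} Write $W_\varphi(z)^{-j}=\sum_{n\in\Z}c_nz^{-n}$. An integration by parts gives
$$y_n=\frac nj\,\frac1{2\pi\ii}\oint z^{n-1}W_\varphi(z)^{-j}dz=\frac nj\,c_n.$$
So the sum in \eqref{series} equals $\frac1{2j}\sum_{n\geqslant1}n\beta^n|c_n|^2$. Parseval's identity for $f(\theta)=W_\varphi(e^{\ii\theta}/b)^{-j}$ yields
$$\sum_{n\in\Z}n\beta^n|c_n|^2=\re\int_\T\ii\bar f\,\partial_\theta f\,d\theta=j\int_\T e^{j\xi}g\,d\theta.$$
It remains to bound the terms with $n<0$. Cauchy's estimate on $|z|=\varrho$ gives $|c_n|\leqslant\varrho^{n-j}e^{C_0\delta_*j}$. Each derivative of $\beta^n|c_n|^2$ in $s$ costs at most a factor $C(j+|n|)$. Since $b_0\varrho>1$, these terms add up to $O(j^q\varrho^{-2j}e^{2C_0\delta_*j})$. This is $O(\vartheta^j)$ by \eqref{theta}.
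\end{proof}

\begin{cor}\label{convex}
Fix $s\in\cC$.
\begin{enumerate}[label=(\roman*)]
\item For all large $k$ and all $n\geqslant1$, one has $\mu_k>\mu_{k+1}>0$ and $\mu_k-2\mu_{k+n}+\mu_{k+2n}>0$.
\item Assume that $\partial_s\xi>0$ at every point $(\varphi,\theta)$ where $\xi$ is maximal. Then, for each $m\geqslant0$, the ratio $\partial_s^m\mu_j/(j^m\mu_j)$ stays between two positive constants for large $j$.
\end{enumerate}
\end{cor}
\begin{proof}
\textbf{(i)} Up to errors $O(\vartheta^k)$, the numbers $2\mu_k$, $2(\mu_k-\mu_{k+1})$ and $2(\mu_k-2\mu_{k+n}+\mu_{k+2n})$ are the integrals of $e^{k\xi}g$ against $1$, $1-e^\xi$ and $(1-e^{n\xi})^2$. By \eqref{theta}, these integrals dominate the errors, uniformly in $n$.

\textbf{(ii)} Let $\mathbb P_j$ be the probability measure proportional to $e^{j\xi}g\,d\varphi\,d\theta$. Differentiating \eqref{formula} gives
$$\frac{\partial_s^m\mu_j}{j^m\mu_j}=\int(\partial_s\xi)^m\,d\mathbb P_j+o(1).$$
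The continuous function $\partial_s\xi$ has a positive lower bound on a neighbourhood of the set where $\xi$ is maximal. The $\mathbb P_j$-measure of this neighbourhood tends to $1$.
\end{proof}

\subsection{Propagation of the non-degeneracy}

List the sites as $j_1,j_2,\dots$, new sites being appended at the end. We denote by $\rr^{[i]}$ the average of $e^{-\ii\varphi_{j_i}}\rr$ over the angles $\varphi_{j_i},\varphi_{j_{i+1}},\dots$. Recall that $\omega=\nu-c\jmath$.

\begin{defin}
A reducible family with $d\geqslant1$ sites is admissible if, at every $s\in\cC$, one has $\|Z-1\|_{\cA^1_\sigma}<\delta_*$ and
\begin{enumerate}[label=\textup{(A\arabic*)}]
\item $\Wr(\partial_s\nu_{j_1},\dots,\partial_s\nu_{j_d})\neq0$;
\item $\Wr(\omega_{j_1},\dots,\omega_{j_d})\neq0$;
\item $\partial_s\xi>0$ at every point $(\varphi,\theta)$ where $\xi$ is maximal;
\item $\rr^{[i]}\not\equiv0$ for $1\leqslant i\leqslant d$.
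\end{enumerate}
\end{defin}

Let $l\neq0$. By Rolle's theorem, (A1) implies that the level sets of $\nu\cdot l$ are finite, and (A2) implies that $\omega\cdot l$ has finitely many zeros. Thus, outside a countable subset of $\cC$,
\begin{equation}\label{generic}
\nu\cdot l\notin\tfrac12\Z\quad\text{and}\quad\omega\cdot l\neq0\qquad\text{for all }l\in\Z^\bS\setminus\{0\}.
\end{equation}

\begin{lem}\label{largeJ}
Let $X$ be admissible with $d$ sites, and let $\kappa>0$. For every sufficiently large $J$ there is a parameter set $\cC_J\subset\cC$, with $|\cC\setminus\cC_J|\leqslant\kappa$, on which $X$ is $(d,\rho_0)$-transversal at $J$ for some $\rho_0>0$. On this set, \textup{(A1)} and \textup{(A2)} hold for the vectors extended by $\nu_J=\lambda_J$ and $\omega_J=\lambda_J-cJ$.
\end{lem}
\begin{proof}
Write $\ell=(l,n)\in\Z^\bS\times\Z$. The divisors are
$$\Delta=\nu\cdot l+n\lambda_J-\lambda_j+\lambda_k,\qquad j-k=\jmath\cdot l+nJ,\qquad j,k\notin\pm(\bS\cup\{J\}).$$

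\noindent$\blacktriangleright$ \emph{Large indices.} The norms $|\lambda_j|_d$ are uniformly bounded, and $|\mu_J|_d\to0$. So there is $C_1\geqslant1$ such that, for large $J$,
$$|\Delta|\geqslant|n|/8\quad\text{if}\quad|n|\geqslant C_1(1+|l|).$$
Suppose now that $|n|<C_1(1+|l|)$. By (A1) and compactness, $\max_{1\leqslant m\leqslant d}|\partial_s^m\nu\cdot l|\geqslant c_1|l|$ for some $c_1>0$. Therefore
$$\max_{1\leqslant m\leqslant d}|\partial_s^m\Delta|\geqslant c_1|l|-C(1+|l|)|\mu_J|_d-C\geqslant\tfrac12c_1|l|$$
if $J$ is large and $|l|\geqslant L$, where $L$ does not depend on $J$. Thus \eqref{trans} holds, with a constant depending on $J$, for all $(l,n)$ outside a finite set $\mathcal E$ which is \emph{independent of $J$}.

\smallskip\noindent$\blacktriangleright$ \emph{The remaining indices.} Fix $s$ satisfying \eqref{generic}, and fix a nonzero $(l,n)\in\mathcal E$. We claim that
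\begin{equation}\label{nonzero}
\inf_{j,k}|\Delta(s)|>0\quad\text{for all large }J.
\end{equation}
If $n=0$, this follows from \eqref{dioph} for $X$. By \eqref{symdiv}, we may now assume $n\geqslant1$ and $j+k\geqslant0$. By \eqref{generic}, $\nu\cdot l+\frac n2\neq0$. So the limit $\nu\cdot l+n\lambda_J$ of the divisors is nonzero for large $J$, and it suffices to show that none of them vanishes.

Suppose that $\Delta=0$ along a sequence $(J,j,k)$ with $J\to\infty$. Then $j\geqslant\frac12(nJ+\jmath\cdot l)\to+\infty$. After extraction, one of three cases occurs.
\begin{enumerate}[label=\textbullet]
\item $k\to+\infty$. Then $\Delta\to\nu\cdot l+\frac n2\neq0$, a contradiction.
\item $k\to-\infty$. In the limit, $\nu\cdot l+\frac n2-1=0$. By \eqref{generic}, $l=0$ and $n=2$. Hence $j+|k|=2J$, with $j\neq J$, and $\Delta=\mu_{|k|}-2\mu_J+\mu_j$. This is positive by Corollary \ref{convex}(i), a contradiction.
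\item $k$ is constant. Then
$$\Delta=\big(\nu\cdot l+\tfrac{n-1}2+\lambda_k\big)-n\mu_J+\mu_j.$$
The bracket does not depend on $J$, so it vanishes, and $\mu_j=n\mu_J$. If $n=1$, Corollary \ref{convex}(i) forces $j=J$, which is excluded. If $n\geqslant2$, then $j>J$ eventually, and $\mu_j<\mu_J<n\mu_J$, a contradiction.
\end{enumerate}
This proves \eqref{nonzero}.

\smallskip\noindent$\blacktriangleright$ \emph{The Wronskians.} Fix $s$. By (A3), Corollary \ref{convex}(ii) applies. Expanding along the last column, we find
$$\Wr(\partial_s\nu,\partial_s\lambda_J)=-\Wr(\partial_s\nu)\,\partial_s^{d+1}\mu_J+O(J^d\mu_J).$$
The first term has exact order $J^{d+1}\mu_J$, so this is nonzero for large $J$. In the same way, $\Wr(\omega,\mu_J)$ is nonzero for large $J$, and it tends to $0$. Now
$$\Wr(\omega,\omega_J)=\big[\Wr(\omega,\tfrac12)-J\Wr(\omega,c)\big]-\Wr(\omega,\mu_J).$$
The bracket is affine in $J$. It either vanishes identically or stays away from $0$ for large $J$. In both cases $\Wr(\omega,\omega_J)\neq0$ for large $J$.

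\smallskip\noindent$\blacktriangleright$ \emph{Conclusion.} Let $\mathcal U_J\subset\cC$ be the set where both Wronskians are nonzero and where $\inf_{j,k}|\Delta|>0$ for every nonzero $(l,n)\in\mathcal E$. These infima are continuous in $s$, because the $\lambda_j$ are uniformly Lipschitz. So $\mathcal U_J$ is relatively open. We have shown that almost every $s$ lies in $\mathcal U_J$ for all large $J$. Hence $|\cC\setminus\mathcal U_J|\to0$. Choose a parameter set $\cC_J\subset\mathcal U_J$ of nearly the same measure. By compactness, the infima have a positive lower bound on $\cC_J$, which completes the proof of \eqref{trans}.
\end{proof}

\begin{prop}\label{induction}
Let $X$ be admissible with width $\sigma$, and let $\kappa>0$ and $\sigma_-<\hat\sigma<\sigma$. For every sufficiently large $J$, and then for every sufficiently small $\epsilon>0$, there is an admissible family $\hat X$ with sites $\bS\cup\{J\}$ and width $\hat\sigma$, over a set $\hat\cC\subset\cC$ with $|\cC\setminus\hat\cC|\leqslant2\kappa$. It satisfies \eqref{close} with $\mathfrak a=1$ and $q=d$.
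\end{prop}
\begin{proof}
Apply Lemma \ref{largeJ}, and then Proposition \ref{add} on $\cC_J$. The estimates \eqref{close} control $d+1$ derivatives, so (A1) and (A2) hold for $\hat X$ when $\epsilon$ is small. So does the bound $\|\hat Z-1\|<\delta_*$.

By (A3) and compactness, there is $\eta>0$ such that, for every $s$, one has $\partial_s\xi\geqslant\eta$ wherever $\xi\geqslant\max\xi-\eta$. Since $\hat\xi-\xi$ and $\partial_s(\hat\xi-\xi)$ are uniformly $O(\epsilon)$, property (A3) persists.

Property (A4) persists for $i\leqslant d$, because $\hat\rr-\rr=O(\epsilon)$. More precisely, $\hat\rr=\rr+\epsilon\,d\rr[h_J]+O(\epsilon^2)$, and $\rr$ does not depend on $\varphi_J$. By \eqref{dr}, $d\rr[h_J]$ is a nonzero real function containing only modes with $l_J=\pm1$. The same formula shows that it is continuous in $s\in\cC_J$, so its norm is bounded below. This gives (A4) for $i=d+1$.
\end{proof}

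\section{Construction of the infinite-dimensional tori}

We first iterate Proposition \ref{induction} and pass to the limit. Each theorem then reduces to finding one admissible family.

\subsection{Passage to the limit}\label{seclimit}

\begin{prop}\label{limit}
Let $X$ be an admissible family over $\cC$ with $d$ sites and width $\sigma>\sigma_-$, and let $\kappa,\eta>0$. There are sites $j_{d+1}<j_{d+2}<\cdots$ and a compact set $\cC_\infty\subset\cC$, with $|\cC\setminus\cC_\infty|\leqslant\kappa$, such that the following holds.

For $s\in\cC_\infty$ and $d\leqslant n\leqslant\infty$, equation \eqref{contour} with $b=b(s)$ has an invariant torus $\rr_n$ in $\cH_{\sigma_-}$ whose sites are the first $n$ of the $j_i$. The torus $\rr_d$ is that of $X$, and $\rr_n\to\rr_\infty$ uniformly. Moreover, $\omega_{n,j}=\lambda_{n,j}-jc_n$ with
\begin{equation}\label{limitbound}
|\rr_n-\rr_d|_1+|c_n-c|_1+\sup_j|\lambda_{n,j}-\lambda_j|_1\leqslant\eta.
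\end{equation}
The solutions on $\rr_\infty$ are not quasi-periodic. The same new sites can be used for finitely many admissible families with the same $\bS$.
\end{prop}
\begin{proof}
Fix widths $\sigma=\sigma_d>\sigma_{d+1}>\dots>\sigma_-$ and put $X_d=X$. Suppose that an admissible family $X_n$ with $n$ sites has been constructed. By \eqref{generic} and (A4), after removing a set of measure at most $2^{-n-2}\kappa$, there is $m_n>0$ such that
\begin{equation}\label{margins}
|\omega_n\cdot l|\geqslant m_n\quad(0<|l|\leqslant n),\qquad\sup_{\varphi,\theta}|\rr_n^{[i]}|\geqslant m_n\quad(i\leqslant n).
\end{equation}
Here $l$ is supported in the first $n$ sites.

Apply Proposition \ref{induction} with a large $J=j_{n+1}$ and a loss of measure at most $2^{-n-2}\kappa$. Every large $J$ is allowed, so finitely many families can share it. Choose $\epsilon$ so small that the changes of
$$Z\in\cA^1_{\sigma_-},\qquad\rr,\qquad c,\qquad(\lambda_j)_j\in\ell^\infty$$
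add up, in the norm $|\cdot|_1$, to at most $2^{-n-2}\min\big(\eta,\min_{d\leqslant p\leqslant n}m_p/p\big)$.

These four quantities converge on the intersection of the parameter sets, and \eqref{limitbound} holds. The inequalities \eqref{margins} hold in the limit with $m_n/2$. Hence $\omega_\infty$ is rationally independent, and $\rr_\infty^{[i]}\not\equiv0$ for all $i$. Let $\cC_\infty$ be a compact subset of the intersection on which \eqref{generic} holds for every $X_n$, with $|\cC\setminus\cC_\infty|\leqslant\kappa$.

Fix $s\in\cC_\infty$ and a phase $\varphi$. By dominated convergence in the Fourier series, the curves $z_n(t,\cdot)$ of \eqref{ansatz} converge in $C^2(\T)$ to $z_\infty(t,\cdot)$, locally uniformly in $t$. By \eqref{vel}, the velocities on the curves converge as well. So the equation $\partial_tz=u(z)$, written in integral form, passes to the limit. Thus properties (i)--(iii) of Definition \ref{deftorus} hold for every $n\leqslant\infty$.

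It remains to prove injectivity. Suppose that $\rr_n(\varphi+\psi,\cdot)=\rr_n(\varphi,\cdot)$ for some $\varphi$ and $\psi$. By Yudovich's uniqueness theorem, the equality holds at $\varphi+\omega_nt$ for all $t$. This orbit is dense by Kronecker's theorem, so the equality holds for every $\varphi$. Hence $e^{\ii l\cdot\psi}=1$ for every $l$ in the Fourier support of $\rr_n$. Since $\rr_n^{[i]}\not\equiv0$, this support contains, for each $i$, a vector $l^{(i)}$ whose $i$-th component is $1$ and whose later components vanish. By induction on $i$, we get $\psi=0$.

Finally, the numbers $\omega_\infty\cdot l^{(i)}$, $i\geqslant1$, are rationally independent Fourier exponents of every solution on $\rr_\infty$. The exponents of a quasi-periodic function span a finite-dimensional space over $\mathbb Q$. So these solutions are not quasi-periodic.
\end{proof}

\subsection{The radius as parameter}

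\begin{proof}[Proof of Theorem \ref{thm1}]
Cut $[b_0,b_1]$ into finitely many intervals, each satisfying the condition $b_1^2<b_0$. By the last statement of Proposition \ref{limit}, it is enough to treat one of them. We take $s=b$.

The polynomials $\Omega_j$, $j\in\bS$, are linearly independent, so their Wronskian has finitely many zeros. Remove a neighbourhood of these zeros of measure at most $\kappa/3$. The Wronskian of the monomials $\partial_b\lambda_j^0=-jb^{2j-1}$ does not vanish for $b>0$.

Order $\bS$ so that $\ta_{j_1}\geqslant\dots\geqslant\ta_{j_d}$. Starting from the Rankine family, apply Proposition \ref{add} $d$ times, with fixed decreasing widths. At the $i$-th step, take
$$J=j_i,\qquad\epsilon=\ta_{j_i},\qquad\mathfrak a=b^{-2},\qquad q=d+2,$$
and remove a set of measure at most $\kappa/(3d)$. The ordering ensures that $\epsilon$ does not exceed the previous scales.

The size bound at each step depends only on the bound at the previous step, and not on $\ta$. By \eqref{close}, the quantities $Z$, $c$, $\Phi$ and $\Lambda$ stay within $O(|\ta|)$ of their equilibrium values, with $d+3$ derivatives. So, for $\varepsilon_0$ small, Lemma \ref{eqtrans}(i) provides the transversality at each step, with a constant independent of $\ta$. There are finitely many orderings of $\bS$, so $\varepsilon_0$ and the constants can be chosen uniformly.

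By \eqref{dr} and \eqref{close}, the step with site $j$ adds to $\rr$ a term
$$\ta_j\big(\cos(\varphi_j+j\theta)+O(|\ta|)\big),$$
which contains only modes with $l_j=\pm1$, and a term $O(\ta_j^2)$. The resulting family therefore satisfies
$$\rr=\sum_{j\in\bS}\ta_j\cos(\varphi_j+j\theta)+O(|\ta|^2).$$
The coefficient of $e^{\ii\varphi_j}$ is $\ta_j\big(\frac12e^{\ii j\theta}+O(|\ta|)\big)$. Indeed, the earlier steps do not contribute to it, and the later ones contribute $O(\ta_j^2)$. This gives (A4). Properties (A1) and (A2) follow by perturbation from the equilibrium, and (A3) holds because $\partial_b\xi=2/b+O(|\ta|)$.

The family is thus admissible. We conclude by Proposition \ref{limit}, applied with $\kappa/3$ and $\eta=|\ta|^2$.
\end{proof}

\subsection{Fixed radius}

We now take $b_0=b_1=b$. Choose $J\geqslant2$ such that $y=\beta^J\leqslant\frac12$, and put $\bS=\{J\}$ and $x=e^{\ii\varphi_J}$. The solutions of $\cF=0$ with this single site are rotating patches, as in \cite{HHHM}. We need to know that their Lagrangian frequency $\nu$ varies with the amplitude.

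\begin{lem}\label{vstate}
Consider the reversible solutions of $\cF=0$ and \eqref{area} for which $a=Z_{-1}/Z_0$ is small and nonzero, $Z=1+ax^{-1}+O(a^2)$ and $\nu=\lambda_J^0+O(a)$. Here $Z_m$ is the coefficient of $x^m$. These solutions lie on a curve analytic in $a$, along which
\begin{equation}\label{twist}
2\nu=1-y-\mathcal Ta^2+O(a^3),\qquad\mathcal T=\frac{J(J-1)}2+\frac{J^2y^2(1-2y)}{(1-y)^2}>0.
\end{equation}
\end{lem}
\begin{proof}
Expanding \eqref{vel} in powers of $\bar z$ inside the patch, we get
$$u=\frac\ii2\Big(z-\sum_{n\geqslant1}(\bar t_{-n}-\beta^nt_n)\bar z^{\,n-1}\Big),\qquad t_n=\frac1{2\pi\ii}\oint_{\partial\mathsf D}\bar\zeta\zeta^nd\zeta.$$
The series converges up to the boundary when $Z$ is close to $1$ in $\cA_\sigma^1$, as one sees by shifting the contour in $w$ in the integral for $t_{-n}$. Let $[f]_m$ denote the coefficient of $x^m$ in $f$. The equation $\cF=0$ becomes
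\begin{equation}\label{oneD}
(2\nu x\partial_x+2c-1)Z=-\sum_{m\geqslant1}\mathsf m_mx^{-m}\bar Z^{mJ-1},\qquad\mathsf m_m=[\bar ZZ^{-mJ}Y]_m-y^m[\bar ZZ^{mJ}Y]_{-m}.
\end{equation}
Dividing $Z$ by $Z_0$ replaces $y$ by $yZ_0^{2J}$. So we first solve \eqref{oneD} with $Z_0=1$, treating $y$ as a parameter.

At $Z=1$ and $c=\frac12$, equation \eqref{oneD} gives
\begin{equation}\label{linoneD}
d\cF[h]=\nu x\partial_xh+\tfrac12\sum_{m\geqslant1}(1-y^m)(h_m+h_{-m})x^{-m}.
\end{equation}
Write $Z=1+a(x^{-1}+U)$, with $U_0=U_{-1}=0$, and $c=\frac12+a\tilde c$. At $a=0$, the equation $a^{-1}\cF=0$ is solved by $U=0$, $\tilde c=0$ and $2\nu=1-y$. Its differential in $(U,\nu,\tilde c)$ is triangular. It is an isomorphism onto $\cA_\sigma$, for $U\in\cA^1_\sigma$, because $m(1-y)>1-y^m$ when $m\geqslant2$. The implicit function theorem gives a locally unique solution, analytic in $(a,y)$. This covers the solutions in the statement, since the mean of \eqref{oneD} shows that they have $\tilde c=O(a)$.

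Comparing powers of $a$ in \eqref{oneD}, we find that $\nu$ and $c$ have no linear term, and that
$$Z=1+ax^{-1}+a^2\mathsf px^{-2}+a^3(\mathsf qx+\mathsf q'x^{-3})+O(a^4)$$
for some real numbers $\mathsf p,\mathsf q,\mathsf q'$. For $n\in\Z$, up to $O(a^4)$,
\begin{align*}
[Z^nY]_1&=a^3(n+1+J)\mathsf q,&[Z^nY]_0&=1,\\
[Z^nY]_{-1}&=a(n+1-J),&[Z^nY]_{-2}&=a^2(n+1-2J)(\mathsf p+\tfrac n2).
\end{align*}
To the same accuracy, it follows that
\begin{align*}
\mathsf m_1&=a(1-y)+a^3\big((1-2J)\mathsf p+(1-y)\mathsf q+y(J-1)(\mathsf p+\tfrac J2)\big),\\
\mathsf m_2&=a^2\big(\mathsf p-y^2(\mathsf p+J)\big).
\end{align*}
The coefficients of $x^0$, $x^{-2}$ and $x$ in \eqref{oneD} give, at leading order,
$$2c-1=-(1-y)(J-1)a^2,\qquad\mathsf m_2=2(1-y)\mathsf pa^2,\qquad\mathsf q=-(J-1)\big(\mathsf p+\tfrac{J-2}2\big).$$
In particular, $\mathsf p=-Jy^2/(1-y)^2$. The coefficient of $x^{-1}$ gives
\begin{align*}
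2\nu&=2c-1+\mathsf m_1/a+(2J-1)\mathsf m_2+O(a^3)\\
&=1-y+J(1-2y)\big(\mathsf p-\tfrac{J-1}2\big)a^2+O(a^3).
\end{align*}
Finally we restore $Z_0$. Condition \eqref{area} reads $\sum_m(1+mJ)Z_m^2=1$. It determines $Z_0$ as an analytic function of $a$, with $Z_0^2=1+(J-1)a^2+O(a^3)$. Replacing $y$ by $y(1+J(J-1)a^2)+O(a^3)$ in the last formula gives \eqref{twist}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Consider the constant Rankine family over $[1,2]$. By Lemma \ref{eqtrans}(ii), it is $(1,\rho_0)$-transversal at $J$. Apply Proposition \ref{add} with $\mathfrak a(s)=s$, $\kappa=\frac14$ and $\epsilon$ small. By \eqref{linoneD}, $h_J=x^{-1}$. We obtain a reducible family with
$$Z=1+\epsilon s\,x^{-1}+O(\epsilon^2),\qquad a=\epsilon s+O(\epsilon^2).$$
Here and below, the remainders in expansions of functions of $s$ are measured in $|\cdot|_1$.

Let us check that this family is admissible for small $\epsilon$. By Lemma \ref{vstate},
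$$|\partial_s\nu+\mathcal T\epsilon^2s|\leqslant C\epsilon^3,$$
which gives (A1). Property (A2) holds because $\omega_J=-\Omega_J(b)+O(\epsilon)$. Next, $W_\varphi(z)=z(1-\epsilon se^{-\ii\varphi_J}z^{-J})+O(\epsilon^2)$, so that
$$\xi=\log\beta+2\epsilon sb^J\cos(\varphi_J+J\theta)+O(\epsilon^2).$$
Where $\xi$ is maximal, the cosine equals $1+O(\epsilon)$. Hence $\partial_s\xi\geqslant\epsilon b^J$ there, which is (A3). Finally, \eqref{dr} gives
\begin{equation}\label{rfinal}
\rr=\beta\epsilon s\cos(\varphi_J+J\theta)+O(\epsilon^2),
\end{equation}
and (A4) follows.

Apply Proposition \ref{limit} with $\kappa=\frac14$ and $\eta=\epsilon^2$. For every $s$ in a compact set of measure at least $\frac12$, we get invariant tori $\rr_n$ of all dimensions $1\leqslant n\leqslant\infty$, for the given radius $b$. They all satisfy \eqref{rfinal}, so they lie in the prescribed ball when $\epsilon$ is small.

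The area and the angular impulse $\int|z|^2\boldsymbol\omega\,dA$ are conserved, hence so is $\int_\T r^2d\theta$. This quantity is constant on each torus, because the orbits are dense. By \eqref{rfinal}, it equals $\frac12\beta^2\epsilon^2s^2$ up to a function of $s$ with Lipschitz constant $O(\epsilon^3)$. It is therefore strictly increasing in $s$. For each $n$, the tori corresponding to different values of $s$ are thus disjoint.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BBM} D. Bambusi, M. Berti, E. Magistrelli, \emph{Degenerate KAM theory for partial differential equations}, J. Differential Equations 250 (2011).
\bibitem{BGR} J. Bernier, B. Gr\'ebert, T. Robert, \emph{Infinite dimensional invariant tori for nonlinear Schr\"odinger equations}, arXiv:2412.11845.
\bibitem{BP} J. Bernier, M. Procesi, \emph{Lagrangian invariant tori for completely resonant nonlinear Schr\"odinger equations}, arXiv:2610.26044.
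\bibitem{BB11} M. Berti, L. Biasco, \emph{Branching of Cantor manifolds of elliptic tori and applications to PDEs}, Comm. Math. Phys. 305 (2011).
\bibitem{BFM} M. Berti, L. Franzoi, A. Maspero, \emph{Traveling quasi-periodic water waves with constant vorticity}, Arch. Ration. Mech. Anal. 240 (2021).
\bibitem{BHM} M. Berti, Z. Hassainia, N. Masmoudi, \emph{Time quasi-periodic vortex patches of Euler equation in the plane}, Invent. Math. 233 (2023).
\bibitem{B82} J. Burbea, \emph{Motions of vortex patches}, Lett. Math. Phys. 6 (1982).
\bibitem{CMP} L. Corsi, R. Montalto, M. Procesi, \emph{Almost-periodic response solutions for a forced quasi-linear Airy equation}, J. Dynam. Differential Equations 33 (2021).
\bibitem{HHHM} F. de la Hoz, Z. Hassainia, T. Hmidi, J. Mateu, \emph{An analytical and numerical study of steady patches in the disc}, Anal. PDE 9 (2016).
\bibitem{E88} L. H. Eliasson, \emph{Perturbations of stable invariant tori for Hamiltonian systems}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 15 (1988).
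\bibitem{FM} L. Franzoi, R. Montalto, \emph{Time almost-periodic solutions of the incompressible Euler equations}, arXiv:2312.10514.
\bibitem{GIP} J. G\'omez-Serrano, A. D. Ionescu, J. Park, \emph{Quasiperiodic solutions of the generalized SQG equation}, arXiv:2303.03992.
\bibitem{HHM} Z. Hassainia, T. Hmidi, N. Masmoudi, \emph{KAM theory for active scalar equations}, arXiv:2110.08615.
\bibitem{HHR1} Z. Hassainia, T. Hmidi, E. Roulley, \emph{Invariant KAM tori around annular vortex patches for 2D Euler equations}, arXiv:2302.01311.
\bibitem{HHR2} Z. Hassainia, T. Hmidi, E. Roulley, \emph{Desingularization of time-periodic vortex motion in bounded domains via KAM tools}, arXiv:2408.16671.
\bibitem{HR} Z. Hassainia, E. Roulley, \emph{Boundary effects on the emergence of quasi-periodic solutions for Euler equations}, arXiv:2202.10053.
\bibitem{HmR} T. Hmidi, E. Roulley, \emph{Time quasi-periodic vortex patches for quasi-geostrophic shallow-water equations}, arXiv:2110.13751.
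\bibitem{H26} G. Huang, \emph{Infinite-dimensional invariant tori for generalized Benjamin--Ono equations on the circle}, arXiv:2612.03140.
\bibitem{MB} A. Majda, A. Bertozzi, \emph{Vorticity and Incompressible Flow}, Cambridge University Press, 2002.
\bibitem{M67} J. Moser, \emph{Convergent series expansions for quasi-periodic motions}, Math. Ann. 169 (1967).
\bibitem{P02} J. P\"oschel, \emph{On the construction of almost periodic solutions for a nonlinear Schr\"odinger equation}, Ergodic Theory Dynam. Systems 22 (2002).
\bibitem{R01} H. R\"ussmann, \emph{Invariant tori in non-degenerate nearly integrable Hamiltonian systems}, Regul. Chaotic Dyn. 6 (2001).
\bibitem{WY} Y. Wu, X. Yuan, \emph{Infinite-dimensional invariant tori for the perturbed modified KdV equation}, arXiv:2611.24652.
\bibitem{Yu} X. Yuan, \emph{KAM theorem with normal frequencies of finite limit-points for some shallow water equations}, Comm. Pure Appl. Math. 74 (2021).
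\bibitem{Y63} V. I. Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963).
\end{thebibliography}

\end{document}
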